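\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{them}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{Que}[dfn]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ann}{\mathbb A}
\title{Density of contact forms with only hyperbolic orbits on closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every contact form on a closed three-manifold is a uniform limit of $C^\infty$ contact forms, with the same kernel, all of whose periodic Reeb orbits are hyperbolic. In particular such forms exist for every cooriented contact structure, tight or overtwisted. This answers a question of T.~Shibata. The main step is to make a pseudo-Anosov map smooth and area preserving without creating a non-hyperbolic periodic point. Each periodic one-pronged singularity is replaced by two non-periodic singular orbits, which accumulate on heteroclinic cycles. We pass from surface maps to contact forms by means of the open books of Giroux and Mohsen.
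\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Let $\lambda$ be a contact form on a closed three-manifold $Y$, with Reeb vector field $X_\lambda$ and contact structure $\xi=\ker\lambda$. A periodic orbit of $X_\lambda$ is \emph{hyperbolic} if its linearized return map on $\xi$ has no eigenvalue on the unit circle. It is then called positive or negative according to the sign of the eigenvalues. When $\lambda$ is nondegenerate, the remaining orbits are called \emph{elliptic}. Forms and diffeomorphisms are of class $C^\infty$ throughout.

Refinements of the Weinstein conjecture ask which of these types must occur. For positive hyperbolic orbits the answer is known.

\begin{them}[\cite{CHP,Sh1,Sh2}]
A nondegenerate contact form on a closed connected three-manifold with at least three simple periodic orbits has a simple positive hyperbolic orbit.
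\end{them}

The case $b_1(Y)>0$ is in \cite{CHP}. For $b_1(Y)=0$, Shibata treated flows with an elliptic orbit in \cite{Sh1} and flows without one in \cite{Sh2}; see also \cite{AS}. He asked where flows of the second kind exist.

\begin{Que}[{\cite[Question 1.8]{Sh1}}]\label{ques}
Which three-manifolds carry a contact form with only hyperbolic periodic orbits?
\end{Que}

The standard examples are contact Anosov flows, such as those of \cite{FH}. They require a fundamental group of exponential growth \cite{PT}. In the other direction, elliptic orbits exist for nondegenerate forms with exactly two simple orbits \cite{HT}, and on pinched or centrally symmetric convex hypersurfaces \cite{Ek,DDE}. A $C^1$-generic area-preserving surface diffeomorphism is Anosov or has elliptic points \cite{Ne}. The smooth nonuniformly hyperbolic maps of Katok \cite{Ka} and Gerber--Katok \cite{GK} have non-hyperbolic periodic points at the singularities of the underlying pseudo-Anosov map.

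Our main theorem shows that neither the manifold, nor the contact structure, nor any $C^0$-open condition on the form forces an elliptic orbit.

\begin{them}\label{main}
Let $\lambda$ be a contact form on a closed three-manifold $Y$ and let $\epsilon>0$. There is a $C^\infty$ function $f$ with $|f|<\epsilon$ such that every periodic Reeb orbit of $e^f\lambda$ is hyperbolic.
\end{them}

Thus the answer to Question \ref{ques} is: all closed orientable ones. Since ECH spectral invariants are monotone and homogeneous in the contact form, the entire ECH spectrum of $\lambda$ is reproduced up to a factor $e^{\pm\epsilon}$ by a nondegenerate form without elliptic orbits. The proof also gives a result for surfaces.

\begin{them}\label{closed}
Every orientation-preserving isotopy class on a closed connected oriented surface contains an area-preserving $C^\infty$ diffeomorphism whose periodic points are all hyperbolic.
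\end{them}

Theorem \ref{main} is false for the $C^2$ norm of $f$, because an orbit with non-real eigenvalues persists under $C^2$-small perturbations. We do not decide the $C^1$ case. Nor do we answer \cite[Question 1.9]{Sh1}, which asks for a form with exactly one elliptic orbit.

\subsection{Idea of the proof and organization}

We prove hyperbolicity with invariant cones, starting from a pseudo-Anosov map. A singularity can be blown up to a circle of saddles, as in \cite{Pr,BT}, but then a disk has to be filled in, and a pseudo-Anosov map of a disk has one-pronged singularities. Such a point has fixed point index zero and can be erased. However, the orbits on its two sides are sheared in opposite senses, and the cone condition fails between them.

We repair this by allowing the cones to be singular along two \emph{non-periodic} orbits. These orbits approach a cycle of heteroclinic tangencies at a geometric rate. After rescaling, the return map near the cycle expands area, and the two orbits become two sources of a planar map. The stable directions have one prong at one source and three at the other. We do the same in backward time and match the two pictures.

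Rescaling near flat tangencies to obtain H\'enon-like maps is a technique of \cite{GTS,BT}. The planar map is a variant of Smale's derived-from-Anosov construction. Non-periodic one-pronged singularities occur, for homeomorphisms, in \cite{dCH}.

For Theorem \ref{main} we deform $\lambda$, at a small cost in the $C^0$ norm, so that almost all of its volume lies near the binding of a Giroux--Mohsen open book \cite{Gi}. The return map of the pages can then be changed at almost no cost. Near the binding we insert a disk map as a plug, in the spirit of \cite{ABHS}.

Section 2 collects the results we quote. In Section 3 we state the key Proposition \ref{key} and derive the results on surfaces from it. Section 4 constructs the planar map, and Section 5 proves Proposition \ref{key}. Section 6 proves Theorem \ref{main}.

\section{Preliminaries}

A map or flow has \emph{property} (H) if all its periodic orbits are hyperbolic. A \emph{direction} is a tangent line. We will use the fact that an element of $SL_2(\R)$ which maps a closed arc of directions into its interior is hyperbolic.

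\subsection{Pseudo-Anosov maps}

Our pseudo-Anosov maps preserve orientation and may have one-pronged singularities; see \cite{FLP}. A point with $k$ prongs has $k$ stable and $k$ unstable prongs, and regular points have $k=2$. A periodic orbit is \emph{unrotated} if its first return map fixes each prong. We use the following facts.

\begin{enumerate}
\item[(P1)] For all $k,k'\ge1$ there is a pseudo-Anosov map of $S^2$ having two unrotated fixed points with $k$ and $k'$ prongs, all other singularities being one-pronged. This follows from the realization theorem of \cite{MS} by taking a power.
\item[(P2)] A pseudo-Anosov map has infinitely many unrotated regular periodic orbits, as one sees from a Markov partition. If it has a one-pronged singularity, then any unstable prong crosses any stable prong along infinitely many orbits with each intersection sign. Indeed, the orientation double cover is connected and lifted prongs are dense in it.
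\item[(P3)] Let $\psi$ be a mapping class of a punctured surface of negative Euler characteristic. After adding one more puncture, there is a pseudo-Anosov class which gives $\psi$ when this puncture is forgotten.
\end{enumerate}

To see (P3), recall that pushing the new puncture along a filling loop is pseudo-Anosov \cite{Kr}. Choose such a class $g$ and a lift $\tilde\psi$ which does not send the attracting point of $g$ to its repelling point. By hyperbolicity of the curve complex \cite{MM}, $g^j\tilde\psi$ is loxodromic, hence pseudo-Anosov, for large $j$.

\subsection{Comparison of contact forms}

For contact forms $\alpha_0,\alpha_1$ on $Y$, let $d(\alpha_0,\alpha_1)$ be the infimum of $\max|f|$ over all diffeomorphisms pulling $\alpha_1$ back to $e^f\alpha_0$. This satisfies the triangle inequality. For a path of contact forms, the proof of Gray's theorem gives
\begin{equation}\label{gray}
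d(\alpha_0,\alpha_T)\le\int_0^T\max|\dot\alpha_t(X_{\alpha_t})|\,dt .
\end{equation}

\begin{lem}\label{compare}
Suppose that $\alpha_0,\alpha_1$ define the same orientation and that $|\alpha_i(X_{\alpha_j})-1|\le\epsilon\le1/2$ for all $i,j$. Then $d(\alpha_0,\alpha_1)\le2\epsilon$.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{compare}]
Put $\alpha_t=(1-t)\alpha_0+t\alpha_1$. At each point, $d\alpha_t$ is the contraction of a positive volume form with a convex combination $X$ of $X_{\alpha_0}$ and $X_{\alpha_1}$. We have $\alpha_t(X)\ge1-\epsilon$ and $|\dot\alpha_t(X)|\le\epsilon$. So $\alpha_t$ is contact and (\ref{gray}) applies.
\end{proof}

\subsection{Approximately holomorphic functions}

Fix a complex structure on $\xi$ compatible with $d\lambda$, and use the associated metric on $Y$. We quote the theorem of Ibort, Mart\'inez-Torres and Presas in the form used by Giroux and Mohsen.

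\begin{them}[\cite{IMP,Gi}]\label{imp}
There are $C,r_0>0$ and, for all large $k$, functions $s_k:Y\to\mathbb C$ such that
\[
|s_k|\le C,\qquad |ds_k-iks_k\lambda|\le C\sqrt k,\qquad|\bar\partial_\xi s_k|\le C,
\]
and such that $|\partial_\xi s_k|\ge r_0\sqrt k$ wherever $|s_k|\le r_0$.
\end{them}

\section{Surface maps with only hyperbolic periodic points}

\subsection{Collars and the key proposition}

\begin{dfn}
A collar with $k$ prongs is a pair $(a,j/k)$, where $j\in\Z/k$ and $a:\R/\Z\to\R$ has exactly $2k$ zeros, all simple. If $j=0$ the collar is called unrotated. Otherwise we require $a$ to be $1/k$-periodic. The collar map is the germ along $\{\rho=0\}$ of the time-one map of
\[
\dot\vartheta=a(\vartheta),\qquad\dot\rho=-\rho\,a'(\vartheta),
\]
composed with $\vartheta\mapsto\vartheta+j/k$.
\end{dfn}

The collar map preserves $d\rho\wedge d\vartheta$, and its periodic points on $\{\rho=0\}$ are hyperbolic saddles. It commutes with rescaling of $\rho$. Hence two area-preserving maps which have the same collar, one on each side of $\{\rho=0\}$, can be glued smoothly. This remains true after multiplying either area form by a positive constant.

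Let $\phi$ be pseudo-Anosov on a closed surface and let $Z$ be a finite invariant set. For each orbit in $Z$ choose a collar with the same number of prongs and the same rotation. Blow up each point of $Z$ to a boundary circle. A \emph{smooth model} of $\phi$ with these collars is an area-preserving diffeomorphism of the resulting surface such that
\begin{itemize}
\item its first return maps near the boundary are the chosen collar maps;
\item it is isotopic to $\phi$ relative to the ends of the prongs, which are placed at the zeros of the functions $a$.
\end{itemize}

For $c>2$ we say that the collars satisfy $(W_c)$ if the following holds. There are four \emph{distinguished zeros}, two with $a'>0$ and two with $a'<0$, in unrotated collars with at least two prongs. To each of them attach the set of zeros at most two places away from it on its circle. These four sets are disjoint. Finally, $|a'|=1/(c-1)$ at the distinguished zeros and $|a'|=1$ at the other zeros in these sets.

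\begin{prp}\label{key}
Suppose that all singularities of $\phi$ outside $Z$ are one-pronged. If $c$ is sufficiently large, then for any collars satisfying $(W_c)$ there is a smooth model of $\phi$ with property (H).
\end{prp}

The proof occupies Sections 4 and 5.

\subsection{Proof of Theorem \ref{closed} under Proposition \ref{key}}

\begin{lem}\label{pieces}
The following exist, are area preserving and have property (H).
\begin{enumerate}
\item A diffeomorphism of the disk with any given collar.
\item A diffeomorphism of the annulus with any two given collars. The difference of the boundary rotation numbers of a lift can be any number compatible with the collars modulo $\Z$.
\item A smooth model of any pseudo-Anosov map, for any $Z$ and any collars.
\end{enumerate}
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{pieces}]
An unrotated collar with twelve prongs can satisfy $(W_c)$: distinguish the zeros numbered $0,6,11,17$. For large $c$, (P1) and Proposition \ref{key} give a disk with this collar, and an annulus joining this collar to any given unrotated one. Gluing them proves 1 for unrotated collars.

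Next suppose that all singularities of $\phi$ outside $Z$ are unrotated. Add them to $Z$, together with four unrotated regular orbits. Give each of these four orbits a collar with one distinguished zero. Apply Proposition \ref{key} and fill the new boundary circles with disks. For a cycle of circles we use a cycle of disks whose first return map is the given disk map. This proves 3 for such $\phi$. By (P1), any two unrotated collars are now joined by an annulus with property (H).

Consider
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$
on $(\R^2/\Z^2)/\pm1$, with $Z=\{(0,0),(0,\frac12)\}$. The right factor fixes the vertical arc joining these points. The left factor is one Dehn twist about a circle separating them. Both preserve the positive quadrant at both points. Hence the boundary rotation numbers differ by $\pm1$.

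Take a smooth model of this map with the same one-pronged collar at both ends. Chains of copies of it and of its mirror image realize every integer difference. Their $k$-fold covers join $(a,0)$ to $(a,j/k)$ for any $1/k$-periodic $a$. Concatenating the annuli obtained so far proves 2, and hence 1 in general. For 3 in general, blow up the rotated singularities and fill them with disks.
\end{proof}

Let $F$ preserve an area form on a surface $\Sigma$. This form induces a closed two-form $\Omega_F$ on the mapping torus $M$, whose kernel directs the suspension flow.

\begin{prp}\label{page}
Let $\Sigma$ be compact, connected and oriented, and let $\psi$ be an orientation-preserving diffeomorphism equal to the identity near $\partial\Sigma$. For each boundary circle choose a collar $(a,j/k)$ and a lift $r\in\mathbb Q$ of $j/k$. Then $\psi$ is isotopic to an area-preserving $F$ with property (H), by an isotopy which near each boundary circle is the collar flow for time $\tau\in[0,1]$ composed with the rotation by $r\tau$. If $\partial\Sigma\neq\emptyset$, we can arrange that $\Omega_F$ is exact.
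\end{prp}
\begin{proof}[\bf Proof of Proposition \ref{page}]
After an isotopy, $\psi$ has fixed points $z_1,\dots,z_m$ with $m\ge3$. If $\partial\Sigma\ne\emptyset$, take them near the boundary and compose $\psi$ with pushes of the $z_i$ along loops whose classes positively span $H_1(\Sigma;\R)$. Their suspensions $\gamma_i$ then positively span the image $W$ of $H_1(M;\R)$ in $H_1(M,\partial M;\R)$.

Collapse the boundary circles to points and apply (P3), with these points and the $z_i$ as punctures. Blow all of them up and take a smooth model with property (H). Fill the circles at the $z_i$ with disks. At the original boundary circles attach annuli which produce the required collars and boundary twisting. This gives $F$.

The form $\Omega_F$ vanishes on $\partial M$, so its Poincar\'e dual lies in $W$. Increasing the area of the disk at $z_i$ by $A_i\ge0$ adds $A_i[\gamma_i]$ to this class. We can therefore make the class zero.
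\end{proof}

Theorem \ref{closed} is the case $\partial\Sigma=\emptyset$.

\section{A planar map with two sources}

\subsection{The flow}

Consider
\begin{equation}\label{flow}
\dot x=y,\qquad\dot y=f(x)+y,
\end{equation}
where $f(x)=2(x\mp2)$ for $\pm x\ge1$ and $\int_{-1}^1f=0$. The divergence is $1$. The energy $y^2/2-\int_0^x f$ increases along nonconstant orbits and takes the same value at the saddles $(\pm2,0)$.

Begin with an odd $f$ whose only other zero is $0$, with $f=-2x$ near $0$. The origin $Q$ is a repelling focus. Each saddle has one stable branch coming from $Q$ and one coming from infinity.

Choose $x_*\in(0,1)$ so that these branches are transverse to $\{x=x_*\}$. Add to $f$ a term $f_1((x-x_*)/r)$, with $f_1$ compactly supported and of mean zero, which creates exactly two further simple zeros. For small $r$ the branches spend time $O(r)$ in its support, so two of them still come from $Q$. The new equilibria are a saddle $S$ and a repelling focus $P$, and we may take $f$ affine near them. By monotonicity of the energy, the stable manifold $\sigma$ of $S$ joins $Q$ to $P$.

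Let $\Gamma$ be the union of $P$, $Q$ and the stable manifolds of the three saddles. Any other orbit eventually stays in $\{\pm x>2\}$, where $A=x\mp2+y$ satisfies $\dot A=2A$. This equation extends $A$ to a submersion on $\R^2\setminus\Gamma$, and $A$ tends to zero along $\Gamma$.

There are no saddle connections, and the unstable branches are transverse to $\ker dA$. By the inclination lemma, $\ker dA$ extends to a continuous invariant line field $\F$ on $\R^2\setminus\{P,Q\}$, tangent to $\Gamma$. The stable manifolds of $(\pm2,0)$, together with $Q$, form a line separating $\{A<0\}$ from $\{A>0\}$. Replacing $f(x)$ by $-f(-x)$ if necessary, we assume that $\sigma$ lies on the positive side.

\begin{lem}\label{transv}
We can choose $f$ as above so that the point reflections $\iota$ at $P$ and $Q$ have the following properties near these points.
\begin{enumerate}
\item $\iota_*\F$ is transverse to $\F$.
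\item The three branches of $\Gamma$ at $Q$ alternate with their images under $\iota$, and near $Q$ we have $\iota(\sigma)\subset\{A<0\}$.
\end{enumerate}
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{transv}]
Translate a source to the origin. Choose a linear complex coordinate $z$ with $\operatorname{Re}z=x$ in which the flow is $\varphi^\tau(z)=e^{\zeta\tau}z$, where $\zeta=\frac12+i\Omega$ and $\Omega>0$. Write $z=e^{\zeta s+i\vartheta}$. The area form is a multiple of $e^sds\wedge d\vartheta$, and
\[
|A|=e^{2s}m(\vartheta)^{-2},\qquad \F=\{ds=(m'/m)\,d\vartheta\}.
\]
The function $m$ has one pole at $P$ and three at $Q$. At a pole, $m$ and $|m'/m|$ tend to infinity. It suffices to make the poles equally spaced, with $m'<0$ on the first half of each interval between poles and $m'>0$ on the second half. Since the number of poles is odd, $m'/m$ then differs from its translate by $\pi$ everywhere. Moreover the conclusions of the lemma persist under small changes of the branches and uniformly small changes of $\F$.

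For $h\in\mathrm{Diff}_+(S^1)$, the area-preserving map
\[
T_h(s,\vartheta)=(s-\log h'(\vartheta),h(\vartheta))
\]
commutes with the flow and transforms $m$ into $(m\circ h)h'$. Some $h$ gives the desired shape. Indeed, take $h$ to be a translation near each pole, up to the points where $m$ equals a large number $B$. The integral of $m$ over each remaining interval is $o(B)$. So there is a function of the desired shape with the same germs at the ends and the same integral. Matching primitives defines $h$.

It remains to approximate $T_h$ by changing $f$. Add the force $-W'(x)$ to the linear system, where $W\in C_c^\infty(0,\infty)$ and $|W''|$ is so small that no equilibrium is created. Call the new flow $\varphi_W^\tau$. A crossing of the supporting strip at large $|z|$ changes $(s,\vartheta)$ by $O(|z|^{-1})$ with all derivatives, as one sees by using $x$ as the independent variable. Successive crossings occur at geometrically growing $|z|$. Hence
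\[
\lim_{\tau\to\infty}\varphi^{-\tau}\varphi_W^{2\tau}\varphi^{-\tau}
\]
exists and is smooth. It preserves area and commutes with the flow, so it equals $T_{h_W}$ for some $h_W$.

Put $W^r=r^2W(\cdot/r)$ and let $r=e^{-\pi j/\Omega}\to0$, so that scaling by $r$ is a map of the linear flow. The same estimate shows that $h_{W_1+W_2^r}\to h_{W_1}h_{W_2}$. Thus the $C^\infty$ closure $\mathcal S$ of the set of all $h_W$ is a semigroup. Also $h_{\epsilon W}=\mathrm{id}+\epsilon V_W+O(\epsilon^2)$, where up to a nonzero constant
\[
V_W(\vartheta)=\int_\R e^{-s}W(\operatorname{Re}e^{\zeta s+i\vartheta})\,ds .
\]
So $\mathcal S$ contains the flows of all the vector fields $V_W$.

These fields form a linear space which is rotation invariant, by scaling of $W$. In Cartesian coordinates, the $l$-th Fourier coefficient of $V_W$ is a nonzero constant times
\[
\int_0^\infty W(x)x^{-1-\nu}dx\int_{-\pi/2}^{\pi/2}(\cos\chi)^{\nu}e^{-il\chi}d\chi,\qquad\nu=2-2il\Omega .
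\]
By Cauchy's beta integral, the second factor is
\[
\frac{\pi\,\Gamma(\nu+1)}{2^\nu\,\Gamma(1+\frac{\nu+l}2)\,\Gamma(1+\frac{\nu-l}2)}\neq0 .
\]
Hence the $V_W$ are dense among vector fields, and $\mathcal S=\mathrm{Diff}_+(S^1)$.

Finally, choose a suitable $W$ at each source and add $-(W^r)'$, centered there, to $f$. As $r\to0$, orbit segments away from the sources spend time $O(r)$ in the supporting strips, so the flow maps converge there in $C^1$. The configuration of $\Gamma$ is therefore unchanged. By the inclination lemma, $\F$ converges on compact sets away from the sources. In the innermost linear neighborhoods it converges, in the coordinates $(s,\vartheta)$, to $T_{h_W}^*\F$. A small $r$ finishes the proof.
\end{proof}

\subsection{Discretization}

Fix this $f$ and a large $y_0$, and put
\[
D_0=[-3,3]\times[-y_0,y_0],\qquad D=[-5,5]\times[-2y_0,2y_0].
\]
We use three parameters $R,\theta,\delta$. \textbf{In the rest of this section, $R$ is large, $\theta$ is small depending on $R$, and $\delta$ is small depending on both.}

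Put $b=e^\theta$. Choose $f_\theta$ equal to $f$ on $[-R,R]$, with $f_\theta'\ge2$ for $|x|\ge1$, such that
\begin{equation}\label{kappa}
\kappa(x)=2(1+b)x+\theta^2f_\theta(x)
\end{equation}
satisfies $\kappa'\le20$ everywhere and $\kappa'=20$ for $|x|\ge R+1$. Note that $\kappa'\ge4-O(\theta)$. A \emph{step} is a map
\begin{equation}\label{step}
(x^-,x)\longmapsto\bigl(x+O(\delta),\ (1+b)x-bx^-+\theta^2f_\theta(x)+O(\delta)\bigr),\qquad|x|\le R+1,
\end{equation}
where the errors are functions of $x$ which are $O(\delta)$ with all derivatives. We apply two given steps alternately, and stop when $|x|>R+1$. We denote their composition by $g$, and assume that $g$ multiplies a smooth area form $\omega$ by a constant.

In the coordinates $x$ and $y=(x-x^-)/\theta$, a step is an Euler approximation of (\ref{flow}) with time step $\theta$. For a direction put
\[
p=dx^-/dx,\qquad w=dy/dx=(1-p)/\theta .
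\]
A step acts on directions by
\begin{equation}\label{riccati}
p\longmapsto\frac{1+O(\delta)}{1+b+\theta^2f'_\theta(x)-bp+O(\delta)} .
\end{equation}
Where $|x|\ge1$, this sends $[-1,1]$ into $(0,1)$. For bounded $w$ it approximates the equation $\dot w=f'(x)+w-w^2$. For $|x|\ge1$ this equation has the attracting solution $w=2$ and the repelling solution $w=-1$.

\begin{lem}\label{passing}
Consider an orbit starting outside $D_0$ and a direction with $p\in[-1,\frac14]$. At every later point of the orbit with $|x|\ge R$, the image direction has $p\in(0,1)$.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{passing}]
As long as the orbit stays in $\{|x|\ge1\}$, we have $p\in(0,1)$ and $w\ge2-o(1)$. Suppose that it enters or jumps over $\{|x|<1\}$. The two sides are treated alike, so assume that it moves to the right.

If $y\ge y_0$ at that moment, the orbit spends time $O(1/y_0+\theta)$ in this strip. Then $w\ge1$ throughout, and the orbit never returns. This covers the orbits which start with $|x|\le3$.

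Otherwise the orbit started in $\{x<-3\}$. We have $y\ge2(x+2)$ when it passes $x=-2$, and this persists up to $o(1)$ until $x=-1$. So it arrives at $x=-1$ with $2-o(1)\le y\le y_0$. By compactness and monotonicity of (\ref{riccati}), it suffices to study the flow, starting from $x=-1$, $y\in[2,y_0]$ and $w=2$.

The energy of this orbit exceeds that of the saddles. Hence $\dot x>0$ forever, and $\ddot x/\dot x$ is a solution of the equation for $w$. Its initial value is $1+2/y\le2$, so $w\ge\ddot x/\dot x$ at all later times. For $x\ge1$ we have $\ddot x+\dot x=2A>0$, and so $w>-1$. Thus $w$ exceeds $1$ after a bounded time. For large $R$ this happens before $x$ reaches $R$.
\end{proof}

From now on $P,Q,S,\sigma,\Gamma$ also denote their continuations for $g$. We define a set of directions $\K(z)$ for $z\in D\setminus\{P,Q\}$. On $\Gamma$ it is the tangent line of $\Gamma$. Any other orbit reaches $\{|x|\ge R\}$. Then $\K(z)$ consists of the directions which do \emph{not} have $p\in(0,1)$ at the first such time. By (\ref{riccati}), a direction outside $\K(z)$ has $p\in(0,1)$ when the orbit stops.

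\begin{lem}\label{cones}
Each $\K(z)$ is a closed arc or a point. The field $\K$ is $g$-invariant and is closed in the bundle of directions over $D\setminus\{P,Q\}$. On a given compact subset of $D\setminus\{P,Q\}$, it is as close to $\F$ as we wish.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{cones}]
Invariance and the shape of $\K(z)$ follow from the definition. Off $\Gamma$, the time used in the definition can only increase at nearby points, and by (\ref{riccati}) a later time gives a smaller arc. So $\K$ is closed there.

Along the final part of an orbit, where $f$ is affine, any direction not close to $w=-1$ acquires $p\in(0,1)$ in bounded time. For large $R$ this gives closeness to $\F$ on compact sets disjoint from $\Gamma$. In particular $\K$ is uniformly transverse to the unstable branches along fundamental domains. The inclination lemma for the inverse map, which is uniform near the time-one map of the flow, now gives both closedness and closeness along $\Gamma$.
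\end{proof}

\subsection{Matching two copies}

The iterates $g^{\lfloor1/(2\theta)\rfloor}$ converge to the time-one map of (\ref{flow}). A focus has no resonances, so by Sternberg's theorem $g$ is smoothly linearizable at $P$ and $Q$, in charts converging to the linear charts of the flow. Let $U$ be the union of two small disjoint round disks in these charts, of fixed size. Then $g^{-1}(U)\subset U$.

Let $\iota:U\to U$ be $-\mathrm{id}$ in each chart. It commutes with $g$. The density of $\omega$ in a linearizing chart is continuous and invariant, hence constant. So $\iota$ preserves $\omega$.

Take two copies of a neighborhood of $U\cup\sigma$, consisting of $U$ and a thin strip along $\sigma$. Label them $+$ and $-$, and identify the two copies of $U$ by $\iota$. The result is an annulus $N$ with smooth core circle $\sigma^+\cup\sigma^-\cup\{P,Q\}$. The two copies carry fields $\K^+$ and $\K^-$.

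\begin{lem}\label{match}
\begin{enumerate}
\item $\K^+$ and $\K^-$ are disjoint over $U\setminus\{P,Q\}$.
\item The closure $\bar\sigma$ extends to a smooth embedded arc $\Lambda$ from the bottom side of $D$ to the top side, passing first through $Q$ and then through $P$. The part $\Lambda\setminus\bar\sigma$ agrees with $\iota(\sigma)$ in $U$, and its tangents avoid $\K$.
\item There are embedded circles $\ell_j\subset N$, parallel to the core and on one side of it, whose tangents avoid $\K^+$ and $\K^-$ wherever these are defined. They converge to the core as $j\to\infty$, in the $C^1$ sense outside $U$.
\end{enumerate}
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{match}]
Lemmas \ref{transv} and \ref{cones} give 1 on fixed annuli around $P$ and $Q$ which contain fundamental domains. Invariance gives it on the punctured disks.

For 2, first consider the flow. Continue the two pieces of $\iota(\sigma)$ as flow lines. The one from $P$ reaches $x=4$, and the one from $Q$ reaches $x=-4$. Continue them vertically, upwards and downwards respectively, and round the corners. Along these arcs $|A|$ has positive derivative, so they are transverse to $\F$. A small perturbation gives the arcs for $g$.

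For 3, we again begin with the flow. Let $A^\pm$ be the function $A$ on the two copies. Between consecutive branches of $\Gamma\cup\iota(\Gamma)$ in $U$, the ratio $|A^+/A^-|$ depends only on $\vartheta$. By transversality it is monotone, with limits $0$ and $\infty$.

Fix one side of the core and a small $\eta>0$. On this side the leaves $\{A^+=\eta\}$ and $\{A^-=\eta\}$ meet once near $P$. They also meet once near $Q$, in the middle one of the three sectors on this side. The two arcs between these points follow $\sigma^+$ and $\sigma^-$ and form a circle with two corners.

Traverse the first arc from $Q$ to $P$ and the second from $P$ to $Q$. Near both corners, $A^-$ decreases along the first arc and $A^+$ increases along the second. Tilt the first arc slightly so that $A^+$ increases, and the second so that $A^-$ decreases. Then round the corners within the convex condition $dA^+>0>dA^-$. We get a smooth circle transverse to both line fields wherever they are defined. Outside $U$ it is $C^1$-close to the core when $\eta$ is small. By Lemma \ref{cones}, a small perturbation $\ell_0$ of it avoids the fields $\K^\pm$ for $g$.

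Since $g$ commutes with $\iota$, we can put $\ell_j=g^{-j}(\ell_0)$. Each of its two arcs avoids the field of its own copy, by invariance. For the other field, consider a tangent line of $\ell_0$. If it is based in $U$, invariance applies again. If not, its backward iterates stay close to the tangent lines of $\sigma$ until they enter $U$, by the inclination lemma. On entering $U$ they avoid the other field by 1, provided $\eta$ was small. They continue to do so by invariance.

The same argument shows that these iterates stay in narrow spiral sectors about their own copy of $\sigma$. So they meet neither the other arc nor the other half of the core, and $\ell_j$ is embedded and disjoint from the core. The convergence follows from the inclination lemma at $S$.
\end{proof}

Exchanging the two copies is an orientation-preserving involution of $N$ which exchanges the sides of the core. It sends $\ell_j$ to a circle $\ell'_j$ with the same properties. It also exchanges $\K^+$ and $\K^-$. Therefore, over $U$,
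\begin{equation}\label{order}
(T\ell_j,\K^+,\K^-)\text{ and }(T\ell'_j,\K^+,\K^-)\text{ have opposite cyclic orders}
\end{equation}
at corresponding points. These orders are determined by the flow and do not depend on $\theta,\delta,j$.

\section{Proof of Proposition \ref{key}}

Let $n$ be the number of orbits of one-pronged singularities outside $Z$.

\subsection{Passages and transitions}

Near $Z$ and the singularities, $\phi$ is the composition of an isometry of finite order with the time-one map of a commuting Hamiltonian flow. The Hamiltonian is a multiple of the product of the two flat coordinates. All constructions below are equivariant under the isometry.

Take transversals to the prongs at distance $1$ from these points. Near each transversal use the flow time $t$ and a multiple $E$ of the Hamiltonian as coordinates. Identify points on the same local orbit of $\phi$, and normalize so that $t\in\R/\Z$ and the area form is $dt\wedge dE$. This gives an \emph{entrance annulus} $\{|E|\le E_*\}$ for each orbit of stable prongs, and an \emph{exit annulus} for each orbit of unstable prongs.

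An orbit which crosses an entrance annulus with $E\ne0$ runs through a sector to an exit annulus. We call this a \emph{passage}. It has the form
\begin{equation}\label{passage}
(t,E)\longmapsto(t+\Phi(E),E),
\end{equation}
where $-\Phi$ is the flow time. The \emph{twist} $E\Phi'(E)$ is a positive constant for $\phi$. We call the first-hit map from the exit annuli to the entrance annuli a \emph{transition}. Put
\[
\V=\{|dt|\le|dE|\},\qquad\Hc=\{|dE|<|dt|\}.
\]
On an exit annulus, $\Hc$ is bounded away from the stable direction. On an entrance annulus, $\V$ is a neighborhood of the unstable direction. We scale up the flat metric at the outset, so that every transition takes many iterates. Then
\begin{equation}\label{sea}
\text{transitions map $\Hc$ into the interior of $\V$.}
\end{equation}

We now insert the collars. Near a zero of $a$, linearizing the equation $\dot\vartheta=a$ linearizes the collar flow. Hence its passages have constant twist. For an unrotated collar, the twist between consecutive zeros $\vartheta_0,\vartheta_1$ is
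\[
1/|a'(\vartheta_0)|+1/|a'(\vartheta_1)| .
\]
Replace each sector at $Z$ by a flow box of length $-\Phi(E)$, where $\Phi$ agrees with the function for $\phi$ near $|E|=E_*$ and with the function for the collar near $E=0$. Along $E=0$ glue these boxes as in the collar. This gives a smooth area-preserving map with the required collars.

We can interpolate over a long range of $\log|E|$. So the twist can be kept above a positive constant independent of $E_*$, and we have complete freedom to make it larger on compact sets of $E\neq0$. The additive constant of $\Phi$ near $E=0$ can be prescribed in a given sector by changing the length of one adjacent prong. For small $E_*$ we have $|\Phi'|\ge3$, so
\begin{equation}\label{ordinary}
\text{passages at $Z$ map $\V$ into $\Hc$.}
\end{equation}
If $n=0$, (\ref{sea}) and (\ref{ordinary}) already give property (H). Assume $n\ge1$.

\subsection{The heteroclinic cycle}

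Let $\Pi_0,\Pi_1$ be the passages with $E>0$ which start at the two distinguished stable prongs. Their twist near $E=0$ is $c$. The passages with $E<0$ which end on the same exit annuli have twist $2$ near $E=0$. Fix $R$ as in Section 4 and put
\[
\theta=n/(2c).
\]
This is as small as we need when $c$ is large.

By (P2), choose for $j=0,1$ a heteroclinic orbit from the exit prong of $\Pi_j$ to the entrance prong of $\Pi_{1-j}$. Choose its sign so that the transition sends $\partial_t$ to a negative multiple of $\partial_E$. Translate the coordinates so that both of its ends are at $(t,E)=(0,0)$.

For $i=1,\dots,n$, choose also a heteroclinic orbit from the $i$-th one-pronged orbit to the entrance prong of $\Pi_1$. It arrives at a point $(t_i,0)$ with $t_i\ne0$. Its sign will be specified in Section 5.4.

We carry out the same construction for $\phi^{-1}$, in the coordinates $(-t,-E)$, with the other two distinguished zeros and the same parameters $\theta,\delta,E_0$. By $(W_c)$, the two constructions involve different prongs and sectors at $Z$. We describe only the first. We choose $E_*$ after all these heteroclinic orbits, so that each of them is a single transition.

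Put $\epsilon_j=(-1)^j$, and with $\kappa$ as in (\ref{kappa}) define
\[
h_j(0)=0,\qquad c\log h_j'(t)=\frac n2+\epsilon_j\delta\,\kappa(\epsilon_jt/\delta),\qquad
\Psi_j(t,E)=\Bigl(h_j(t),\frac E{h_j'(t)}\Bigr).
\]
We have $c\,h_j''/h_j'=\kappa'$. So near the origin $D\Psi_j$ is close to $\mathrm{diag}(b,b^{-1})$, uniformly for small $\delta$.

Let $\Theta$ rotate the circle of radius $r$ in the $(t,E)$-plane clockwise by $\beta(r)$. Here $\beta$ is nondecreasing, $r\beta'$ is small, $\beta=0$ for $r\le r_1$, and $\beta=\pi/2$ for $r\ge r_2$.

In a small disk $B_j$ about the origin of the exit annulus of $\Pi_j$, we replace the transition by an area-preserving map $L_j$, called a \emph{link}, such that
\begin{itemize}
\item $L_j$ is the old transition near $\partial B_j$;
\item $L_j=\Theta\Psi_j$ on $\Psi_j^{-1}\{r\le r_2\}$;
\item elsewhere in $B_j$, the vector $DL_j(\partial_t)$ points within $\pi/12$ of $-\partial_E$.
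\end{itemize}
To construct it, note that the matrices in $SL_2(\R)$ sending $\partial_t$ to a negative multiple of $\partial_E$ form a connected set. Follow a path in this set by many small steps on nested annuli, cutting off a generating function at each step. The radii can be chosen independent of $\delta$, and $DL_j$ stays bounded when the whole picture is shrunk. This change amounts to composing the surface map with a diffeomorphism supported in a disk.

Choose $E_0$ very small and put $u=c\log(E/E_0)$. We require that $u\le n+2$ imply $E<r_1/100$. We now fix the functions $\Phi$ of $\Pi_0$ and $\Pi_1$ on a range of heights containing the $B_j$ and their images. We require $d\Phi/du\ge1$ throughout this range and, modulo $1$,
\begin{equation}\label{phase}
\begin{aligned}
\Pi_0:&\quad\Phi=u+n/2&&\text{for }u\le n+1,\\
\Pi_1:&\quad\Phi=u&&\text{for }u\le\tfrac14,\\
\Pi_1:&\quad\Phi=u-t_i&&\text{for }|u-i|\le\tfrac14,\quad i=1,\dots,n .
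\end{aligned}
\end{equation}
We also require $d\Phi/du\ge2$ for $u\ge n+2$, and call such passages \emph{high}. Finally we take $\delta$ sufficiently small.

Call $u_*$ a \emph{resonant height} for $\Pi_1$ if $u_*\in\Z$, and for $\Pi_0$ if $u_*\in n/2+\Z$. Near such a height on the exit annulus of $\Pi_j$, define $x,x^-$ by
\begin{equation}\label{chart}
t=\epsilon_j\delta x,\qquad u-u_*=\epsilon_j\delta(x+bx^-).
\end{equation}
The map $\Psi_j$ replaces $t$ by $\epsilon_j\delta(bx+O(\delta))$ and lowers $u$ by $n/2+\epsilon_j\delta\kappa(x)$. Suppose that the next passage is given by one of the first two lines of (\ref{phase}). It then adds to $t$ the new deviation from resonance, which is $\epsilon_j\delta(x+bx^--\kappa(x))$. Since $\epsilon_{1-j}=-\epsilon_j$, the composition is
\[
(x^-,x)\longmapsto\bigl(x+O(\delta),\ \kappa(x)-(1+b)x-bx^-+O(\delta)\bigr).
\]
This is a step (\ref{step}), and it does not depend on $u_*$. The composition $g$ of two steps multiplies $\omega=e^{(u-u_*)/c}dx\wedge dy$ by $b^2$. So Section 4 applies.

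Let $D_i$ be the copy of $D$ at the height $u_*=i$ in the exit annulus of $\Pi_1$, for $i=1,\dots,n$. By (\ref{phase}), its points entered $\Pi_1$ near $(t_i,0)$. They therefore come from the $i$-th one-pronged orbit and not from a link. From $D_i$ on, an orbit follows the steps (\ref{step}) until $|x|>R+1$.

\subsection{Directions along the cycle}

An \emph{excursion} is a maximal sequence of passages at $Z$ joined by the links $L_0,L_1$. It is \emph{special} if its first passage ends in the interior of some $D_i$.

\begin{lem}\label{exc}
The following hold along periodic orbits.
\begin{enumerate}
\item A finite excursion which is not special maps $\V$ into $\Hc$.
\item In a special excursion, a direction outside $\K$ at the point of $D_i$ ends in $\Hc$.
\item A periodic orbit which consists of one infinite excursion is hyperbolic.
\end{enumerate}
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{exc}]
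Excursions without links are covered by (\ref{ordinary}). For $E>0$, describe directions at the entrance and at the exit of $\Pi_j$ respectively by
\[
q=-\frac{E\,dt}{c\,dE},\qquad v=\frac{c\,dE}{E\,dt}-1 .
\]
In the chart (\ref{chart}) we have $v=bp$. Differentiation gives
\begin{equation}\label{vq}
\Pi_j:\quad v=\frac1{d\Phi/du-q}-1,\qquad\qquad\Psi_j:\quad\frac1q=\frac{\kappa'-1-v}{h_j'} .
\end{equation}
Here $h_j'$ is as close to $1$ as we wish. Call a direction \emph{reset} if $v\in[-1,\frac14]$. A passage gives $v\in(-1,\frac14)$ if $|q|<\frac15$, in particular for directions in $\V$. A high passage does so if $|q|\le1$.

A visit to $B_j$ is \emph{central} if $E>0$, $|t|\le\delta(R+1)$, and its image under $\Psi_j$ lies in $\{r\le r_1\}$. A \emph{run} is a maximal sequence of consecutive central visits with no high passage between them. Each central visit lowers $u$ by $n/2+O(\delta)$, so runs on periodic orbits are finite. We show by induction that
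\begin{itemize}
\item each run, other than the initial run of a special excursion, starts with a reset direction;
\item after each run and the passage following it, $v\in[-1,2]$;
\item after each high passage, and after each non-central visit followed by $\Pi_0$ or $\Pi_1$, we have $v\in(-1,\frac14)$.
\end{itemize}

\medskip\noindent\textbf{Case 1. A non-central visit.}
The incoming direction has slope $O(|E|)$. We claim that its slope $dE/dt$ after $\Psi_j$ is at most $-m|E|/c$, where $E$ is the new height and $m$ is as follows.

If $E>0$ and $|t|>\delta(R+1)$, then $\kappa'=20$ and $v\le2$, so we can take $m=16$.

If $E<0$, the preceding passage has twist $2$ and, by $(W_c)$, begins the excursion. The incoming slope is then close to $E/2$. The map $\Psi_j$ subtracts $\kappa'E/c$ and divides by $h_j'^2$. As $c$ is large, we can again take $m=16$.

In the remaining case $E\ge r_1/2$. The preceding passage was high, so the direction is reset and we can take $m=2$.

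The map $\Theta$ turns every direction clockwise by at least $\beta(r)$ and by at most slightly more than $\pi/2$. It changes $E$ by at most $r\beta(r)$, and $mr/c<1$. Consequently the outgoing direction makes a clockwise angle $\chi$ with the $t$-axis, where
\[
\arctan(m|E_{\rm out}|/c)\le\chi\le2\pi/3 .
\]
This also holds in the outer part of $B_j$, where $\chi\in[\pi/3,2\pi/3]$.

If $E_{\rm out}<0$, then $dt/dE\le1$. The next passage adds $\Phi'\le-3$ to this ratio, giving a direction in $\Hc$. By $(W_c)$ the excursion ends there.

If $E_{\rm out}>0$, then $-E_{\rm out}/c\le q\le1/m$. For $m=16$ the next passage resets the direction. For $m=2$ it does so if it is high. If it is not high, then $E_{\rm out}<r_1/100$, while the angle before applying $\Theta$ was at least $\arctan(r_1/2c)$. So $|q|<\frac15$ in this case too.

\medskip\noindent\textbf{Case 2. A run containing no passage $\Pi_1$ with $u\le\frac14$.}
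Its passages $\Pi_1$ have heights in $(\frac14,n+2)$, spaced by $n+O(\delta)$. So there are at most three of them, and the run has at most eight visits. By (\ref{vq}), a visit followed by a passage sends $v\in[-1,1]$ to a value between $-1$ and $1/(2-v)+o(1)$. Eight iterations of $v\mapsto1/(2-v)$ take $\frac14$ to $\frac{25}{28}$. Hence $v\in[-1,1]$ and $0<q<1$ throughout the run.

\medskip\noindent\textbf{Case 3. A run containing a passage $\Pi_1$ with $u\le\frac14$.}
A passage between central visits has $\Phi\in\Z+O(\delta)$. So this passage is within $O(\delta)$ of a resonant height, and the same is then true of the neighboring ones. The preceding passage $\Pi_1$ of the run, if there is one, is near an integer height at most $n$. Heights $1,\dots,n$ are excluded by (\ref{phase}), since $t_i\ne0$. By induction all passages inside the run are given by the first two lines of (\ref{phase}). So the run is an orbit of the steps (\ref{step}).

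Suppose that its first point lies in $D_0$. Then $|x^-|<R$. Going back one passage, we find either a central visit, contrary to maximality, or that the point lies in the interior of some $D_i$. Thus, except at the start of a special excursion, the run starts outside $D_0$. Lemma \ref{passing} then gives $v=bp\in(0,2)$ at its end. For the initial run of a special excursion the same conclusion follows from the definition of $\K$.

\medskip
This completes the induction. A direction with $v\in[-1,2]$ lies in $\Hc$, which proves 1 and 2. In the situation of 3, the orbit has a high passage or a non-central visit. At the exit which follows, the return derivative maps the arc $v\in[-1,\frac14]$ into its interior.
\end{proof}

\subsection{Removing the one-pronged singularities}

Fix $i$, and let $\Ann^-$ and $\Ann^+$ be the entrance and exit annuli of the $i$-th one-pronged orbit. Let $D^+\subset\Ann^+$ be the preimage of $D_i$. Let $D^-\subset\Ann^-$ be the corresponding set for the inverse map. Both are identified with $D$, and both identifications carry the area form to the same multiple of $\omega$.

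The sets $D^\pm$ have diameter $O(\delta)$, and after rescaling the identifications tend to affine maps as $\delta\to0$. By (\ref{sea}) and (\ref{vq}), directions in $\Hc$ correspond to directions with $p$ close to $0$. These are nearly vertical in $D$. Whether $y$ increases or decreases along $\partial_t$ is determined by the sign of the heteroclinic orbit. By (P2) we can choose this freely for $D^+$ and for $D^-$.

Define $\K^\pm$ on $\Ann^\pm\setminus\{P,Q\}$ to be $\K$ in the interior of $D^\pm$ and $\V$ elsewhere. Lemma \ref{passing} gives $\K\subset\V$ on $\partial D^\pm$. So these fields are closed.

\begin{lem}\label{middle}
For a suitable choice of the two signs, there is an area-preserving diffeomorphism $G:\Ann^-\to\Ann^+$ which equals the passage of $\phi$ near the boundary, sends $P,Q$ to $P,Q$, and satisfies
\begin{equation}\label{sep}
G_*\K^-\cap\K^+=\emptyset .
\end{equation}
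\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{middle}]
\textbf{Step 1. The map near a core circle.}
Close up the arc $\Lambda\subset D^\pm$ of Lemma \ref{match} to a core circle $\Lambda^\pm$ of $\Ann^\pm$, using an arc of slope $O(\delta)$. We adjust these arcs so that $\int_{\Lambda^\pm}E\,dt=0$. The tangents of $\Lambda^\pm\setminus\bar\sigma^\pm$ avoid $\K^\pm$.

Put $G=\iota$ on $U$. Extend it along the circle, sending $\sigma^-$ onto $\Lambda^+\setminus\bar\sigma^+$ and $\Lambda^-\setminus\bar\sigma^-$ onto $\sigma^+$. By the symplectic neighborhood theorem for arcs, it extends to an area-preserving map of a neighborhood. We choose the two signs to be opposite. Then $G$ preserves the homotopy class of the oriented $t$-circle, and hence sends the upper side to the upper side.

Condition (\ref{sep}) holds on $U$ by Lemma \ref{match}. At every other point of $\Lambda^+$, one of the two fields is the tangent line and the other avoids it. By closedness, (\ref{sep}) holds on a neighborhood. For large $j$ this neighborhood contains $\ell_j$ and $\ell_j'$, and their tangents avoid both fields.

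Reversing both signs exchanges which of these two circles is the upper one. By (\ref{order}) we can therefore arrange the following. In positively oriented coordinates $(\psi,I)$ in which the circle is a level of $I$, the ratio $d\psi/dI$ is larger on $G_*\K^-$ than on $\K^+$ along the upper circle, and smaller along the lower circle.

\medskip\noindent\textbf{Step 2. Foliating the remaining annuli.}
Consider the part of $\Ann^+$ above the upper circle. It does not contain $P$ or $Q$. Cut it along a vertical segment far from $D^+$, obtaining a rectangle. At each point, the vectors whose direction avoids $\K^+$ form two opposite open convex cones.

A partition of unity therefore gives a nowhere zero vector field avoiding $\K^+$. We take it tangent to a foliation by circles near the upper circle. We take it to have slope $O(\delta)$ near the cut, and to equal $\partial_t$ above a height $O(\delta)$. By the Poincar\'e--Bendixson theorem all its orbits cross the rectangle. Its return map moves points by $O(\delta)$. We make the return map the identity by changing slopes by $O(\delta)$ near the cut, where $\K^+=\V$.

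This gives a foliation by circles avoiding $\K^+$. Do the same in $\Ann^-$, in such a way that the two foliations correspond under $G$ near the upper circle.

\medskip\noindent\textbf{Step 3. Extension by a shear.}
Take action-angle coordinates $(\psi,I)$ for the two foliations, equal to $(t,E)$ near $E=E_*$. The ranges of $I$ agree, by the area normalization in Step 1. Near the upper circle,
\[
G(\psi,I)=(\psi+\chi(I),I)
\]
for some function $\chi$. A map of this form adds $\chi'$ to $d\psi/dI$, and this ratio is bounded on $\K^\pm$. By Step 1, increasing $\chi'$ preserves (\ref{sep}).

So we make $\chi'$ very large before leaving the neighborhood in Step 1, and keep it large until the coordinates are standard. From there on, $\chi'\ge3$ suffices. The passage of $\phi$ has $\Phi'>3$ near $E=E_*$, so we can arrange $\chi=\Phi$ modulo $1$ there. Below the lower circle we do the same with $\chi'$ negative, which is the sign of $\Phi'$ near $E=-E_*$.
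\end{proof}

We now realize $G$ as a passage. Adding full twists near the upper boundary with positive sign, or near the lower boundary with negative sign, preserves (\ref{sep}). So we may assume that a lift of $G$ agrees with the lifted passage of $\phi$ near both boundary circles. By the theorems of Smale and Moser we can then write
\[
G=G_1G_2,\qquad G_1(t,E)=(t-T(E),E),
\]
where $T$ is smooth, $T=-\Phi$ near $|E|=E_*$, and $G_2$ is a compactly supported Hamiltonian diffeomorphism. The flux has been absorbed in $T$. By fragmentation \cite{Ba}, $G_2$ is a finite product of area-preserving maps supported in disks of $t$-width less than $1$. Adding equally many twists near the two boundaries makes $T$ positive everywhere and arbitrarily large over these disks.

Replace the singular region by the flow box $\{0\le t\le T(E),\ |E|\le E_*\}$, on which the return map is $t\mapsto t+1$. Insert the factors of $G_2$, in order, on widely separated lifts of their disks. Every orbit crosses this box in finite time, and the passage is $G$.

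\subsection{Completion of the proof}

Doing this for $i=1,\dots,n$ gives an area-preserving $C^\infty$ diffeomorphism $F$. It is a smooth model of $\phi$, since away from the collars we have changed $\phi$ only in disks.

Consider a periodic orbit of $F$. If it meets no entrance annulus, it consists of boundary saddles or it is a regular orbit of $\phi$. In both cases it is hyperbolic. If it is one infinite excursion of $F$ or of $F^{-1}$, Lemma \ref{exc} applies.

Otherwise, divide the orbit into blocks. Each passage $G$ forms a block, together with the special excursion which follows it and the special excursion of $F^{-1}$ which precedes it, when these occur. The remaining blocks are non-special excursions of $F$ or $F^{-1}$. Consecutive blocks are separated by unmodified transitions.

Every block maps $\V$ into $\Hc$. Since these two sets are complementary, this property is the same for a map and for its inverse. So for non-special excursions it is Lemma \ref{exc}. In a block containing $G$, a direction starting in $\V$ arrives at $\Ann^-$ in $\K^-$, by Lemma \ref{exc} for $F^{-1}$. It leaves $\Ann^+$ outside $\K^+$ by (\ref{sep}), and it ends in $\Hc$ by Lemma \ref{exc}. The points $P,Q$ do not occur, because $u\to-\infty$ along their forward orbits.

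Together with (\ref{sea}), this shows that the return derivative maps $\V$ into its interior. The orbit is hyperbolic, and Proposition \ref{key} is proved. \qed

\section{Proof of Theorem \ref{main}}

We may assume that $Y$ is connected. It suffices to find forms with property (H) arbitrarily close to $\lambda$ for the distance $d$.

Let $s=s_k$ be as in Theorem \ref{imp}, with $k$ large. Below, $C$ and $c$ denote positive constants independent of $k$. Put
\[
B=s^{-1}(0),\qquad r=|s|,\qquad\tau=\frac{\arg s}{2\pi},\qquad\nu=\frac{2\pi}k\,d\tau,\qquad\mu=\lambda-\nu .
\]
Define $J$ by $\lambda\wedge dr\wedge\nu=J\,\lambda\wedge d\lambda$. Theorem \ref{imp} gives
\begin{equation}\label{est}
|\mu(X_\lambda)|\le\frac C{r\sqrt k},\qquad\qquad J\ge\frac cr\quad\text{for }r\le r_0 .
\end{equation}
Thus $\tau$ is a submersion off the link $B$ and defines an open book. The link is nonempty by Stokes' theorem. The pages are connected because a meridian has degree one under $\tau$.

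The angle between $B$ and $\xi$ is bounded below independently of $k$. So on every sufficiently small ball there is a coordinate function which increases along $B$. Consequently every component of $B$ has length $L=\int\lambda\ge c$.

\begin{lem}\label{normal}
There is a contact form $\alpha$ with $d(\lambda,\alpha)\le C/\sqrt k$ and $|\nu(X_\alpha)-1|\le1/k$ off $B$, such that near each component of $B$
\begin{equation}\label{tube}
\alpha=I\nu+(1-I)L\,d\varphi .
\end{equation}
Here $\varphi\in\R/\Z$ is a coordinate along the component, and $(\sqrt I,2\pi\tau)$ are smooth polar coordinates on a normal disk.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{normal}]
Let $h(r)$ be smooth and nondecreasing, equal to $r^2$ for $r\le r_0/2$ and constant for $r\ge r_0$. For $t\ge0$ put $\chi=e^{-th(r)}$ and $\lambda_t=\nu+\chi\mu$. This form is smooth on $Y$. Direct calculation gives
\[
\lambda_t\wedge d\lambda_t=\chi\Delta\,\lambda\wedge d\lambda,\qquad
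\Delta=1-(1-\chi)\mu(X_\lambda)+th'J .
\]
For $r\le r_0/2$ we have $1-\chi\le r\sqrt t$, so (\ref{est}) gives $\Delta\ge c(1+t)$. For $r\ge r_0/2$ we have $\Delta\ge\frac12$. Hence $\lambda_t$ is contact.

From $\mu\wedge d\lambda_t=\chi\,\mu\wedge d\lambda$ we get $\mu(X_{\lambda_t})=\mu(X_\lambda)/\Delta$. Therefore
\[
|\dot\lambda_t(X_{\lambda_t})|=\frac{h\chi|\mu(X_\lambda)|}\Delta\le\frac C{\sqrt k\,(1+t)^{3/2}} .
\]
By (\ref{gray}), $d(\lambda,\lambda_t)\le C/\sqrt k$ for all $t$.

Now fix $k$ and let $t\to\infty$. The function $1-\nu(X_{\lambda_t})=\chi\mu(X_\lambda)/\Delta$ tends to zero uniformly on $\{r\ge t^{-1/2}\}$. Near a component of $B$, choose $\varphi$ so that $\lambda$ restricts to $L\,d\varphi$ on it, and use the coordinates $(\varphi,z)$ with $z=\sqrt t\,s$. On $\{|z|\le3\}$ the forms $\lambda_t$ converge in $C^\infty$ to (\ref{tube}) with $I=1-e^{-|z|^2}$. The Reeb field $X$ of this limit satisfies $\nu(X)=1$.

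For large $t$, use a fixed cutoff to replace $\lambda_t$ by the limit on $\{|z|\le2\}$. By Lemma \ref{compare} the cost in $d$ tends to zero.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Remove the tubes $\{I<I_0\}$, for a small $I_0$, and call the rest $M$. It is a mapping torus, with coordinates $(\tau,\varphi)$ on each boundary torus. For small $\eta>0$ put
\[
\alpha'=\nu+\chi(\alpha-\nu),
\]
where now $\chi$ is a nonincreasing function of $I$, equal to $1$ near $B$ and to $\eta$ on a neighborhood of $M$. On $M$ we have $d\alpha'=\eta\,d\alpha$. On each tube $\alpha'$ again has the form (\ref{tube}), with the new coordinate $1-\chi\cdot(1-I)$. We rename this coordinate $I$; it ranges over $[0,1-O(\eta)]$. The Reeb fields of $\alpha$ and $\alpha'$ are parallel, and Lemma \ref{compare} gives $d(\alpha,\alpha')\le C/k$.

\medskip\noindent\textbf{The tubes.}
By Lemma \ref{pieces} and the theorems of Smale and Moser, there is a Hamiltonian $K(\varphi,I,\vartheta)$ on the disk $\{I\le1\}$, one-periodic in the time $\varphi$, which has property (H) and equals $(I-1)\sin2\pi\vartheta$ near the boundary. We fix it independently of $k$. On a tube put $N=\lfloor kL/2\pi\rfloor\ge ck$ and
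\begin{equation}\label{plug}
\alpha_K=\frac{2\pi}k\Bigl(I\,d\tau+\bigl(N(1-I)-K(\varphi,I,\tau-N\varphi)\bigr)d\varphi\Bigr).
\end{equation}
The kernel of $d\alpha_K$ is the suspension of $K$, seen in a rotating frame. So it has property (H).

Normalize the kernels of the differentials of (\ref{tube}) and (\ref{plug}) by $d\varphi=1$. Each of the two forms takes the value $\frac{2\pi}k(N+O(1))$ on each of these vector fields, since $K$ and $I\partial_IK$ are bounded. Thus $\alpha_K$ is contact, and the two forms satisfy the hypothesis of Lemma \ref{compare} with error $C/k$.

Near $I=1$, with $\vartheta'=\varphi-\tau/N$ and a suitable normal coordinate $\rho\ge0$, formula (\ref{plug}) reads
\[
\alpha_K=\nu+\rho\bigl(d\vartheta'-a(\vartheta')\,d\tau\bigr),\qquad
a(\vartheta')=\frac1{N-\sin2\pi N\vartheta'}-\frac1N .
\]
So along the boundary torus the flow is the suspension of the collar $(a,1/N)$.

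\medskip\noindent\textbf{The pages.}
Apply Proposition \ref{page} to the monodromy of $M$, with these collars and the lifts $1/N$. We obtain a one-form $\beta$ on $M$ such that $d\beta$ is positive on the pages and its kernel has property (H). After adding an exact form, near each boundary torus
\[
\beta=\rho\bigl(d\vartheta'-a(\vartheta')\,d\tau\bigr)+A\,d\tau+A'd\varphi,\qquad\rho\le0,
\]
with constants $A,A'$. The form $\beta$ depends on $k$ but not on $\eta$. Define
\[
\alpha''=\nu+\eta\beta\ \text{ on }M,\qquad
\alpha''=\Bigl(1+\frac{\eta Ak}{2\pi}\Bigr)\alpha_K+\eta A'd\varphi\ \text{ on each tube.}
\]
After a linear rescaling of $\rho$ on each side, these are given by the same formula near the boundary tori. So they define a smooth form. For small $\eta$ it is contact, and it has property (H).

\medskip\noindent\textbf{Comparison.}
Keep $k$ fixed and let $\eta\to0$. On $M$, both $\alpha'$ and $\alpha''$ tend to $\nu$. Their Reeb directions do not depend on $\eta$ and are positively transverse to the pages. So $\alpha'(X_{\alpha''})$ and $\alpha''(X_{\alpha'})$ tend to $1$ there. On the tubes, identified by rescaling $I$ by $1+O(\eta)$, these values are within $C/k+o(1)$ of $1$.

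The identification may have a corner along the boundary tori. We smooth it in a thin neighborhood, keeping $(\tau,\varphi)$ fixed. In that neighborhood both forms are combinations of $d\tau$ and $d\varphi$ close to $\nu$, and both Reeb fields have bounded $d\varphi/d\tau$. So the estimates are unaffected.

Lemma \ref{compare} now gives $d(\alpha',\alpha'')\le C/k$ for small $\eta$. Altogether $d(\lambda,\alpha'')\le C/\sqrt k$. Since $k$ is arbitrarily large, Theorem \ref{main} follows.
\end{proof}

\end{document}
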